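\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem*{prop*}{Proposition \thesubsection}
\newtheorem*{thm*}{Theorem \thesubsection}
\newtheorem*{lem*}{Lemma \thesubsection}
\newtheorem*{kor*}{Corollary \thesubsection}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\alt}{\operatorname{alt}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}

\begin{document}
\title[Limits of automorphisms]{On uniform limits of automorphisms of flat geometric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

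\begin{abstract}
By the Eliashberg--Gromov theorem, a diffeomorphism which is a uniform limit of symplectomorphisms is symplectic. We prove the corresponding statement for flat $G$--structures for every connected perfect linear group $G$. More generally, it holds for every real algebraic group which has no composition factor of one explicitly described kind. For the standard $G$--structure on a torus it holds for all algebraic groups. No bounds on derivatives are assumed, and the automorphism groups may be infinite dimensional.
\end{abstract}

\maketitle

\section{Introduction}\label{1}

This article is concerned with the position of the automorphism group of a geometric structure inside the group of all diffeomorphisms. Being an automorphism is a condition on derivatives, and usually a nonlinear one. So there is no evident reason why it should pass to uniform limits. If it does, the structure is called \textit{$C^0$--rigid}.

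For structures which determine a Cartan connection, automorphism groups are well understood. \v Cap and Neusser \cite{CN} showed for several types of generic distributions how their size can be bounded by linear algebra. These groups are closed under uniform limits by a theorem of Frances and Melnick \cite{FM} on parabolic geometries, which Erickson \cite{Er} has extended to a large class of Cartan geometries. As pointed out in \cite{CN}, other distributions have infinite dimensional automorphism groups. By Tanaka's finiteness criterion \cite{Ta}, this can be traced back to a linear Lie algebra of infinite type. Thus the basic examples beyond the reach of Cartan connections are the maps whose derivative lies everywhere in a fixed linear group $G$. These are the automorphisms of flat $G$--structures.

For irreducible $G$, Cartan's classification shows that the essential case is the symplectic group. Here $C^0$--rigidity is the theorem of Eliashberg \cite{El} and Gromov \cite{Gr,PDR}. Analogs are known for contact structures \cite{MS} and for Poisson structures \cite{Jo}. Reducible groups admit no classification. They lead to nonlinear systems in which unbounded derivatives get multiplied with each other, and for such systems one does not in general expect weak limits of solutions to be solutions.

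We show that the group property forces rigidity. The main result is Theorem \ref{2.2}. It gives $C^0$--rigidity of flat $G$--structures for all connected perfect groups, for all algebraic groups which are reductive or unipotent, and for many others. On tori it gives $C^0$--rigidity for every algebraic group. The hardest case is that of a special linear or symplectic group which acts on several composition factors at once. The answer is not complete. For composition factors of one kind, which we call critical, the local theorem needs an additional assumption on a Jacobian. We do not know whether it can be dropped, and we do not treat curved structures.

The proof averages a map along the subspaces of a composition series, one after the other. Averaging destroys the equations, and the point is to find a class of errors which are not amplified by the unbounded derivatives. The integrations by parts are instances of the div--curl lemma \cite{Mu}. The use of Lagrangian tori in \ref{3.1} follows an idea of Sikorav \cite{Si}, and the argument with displacement energy there is standard in $C^0$--symplectic topology, compare \cite{Jo}.

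\section{Maps with derivative in a linear group}\label{2}

\subsection{Composition factors}\label{2.1}
Let $V$ be a finite dimensional real vector space. By an \textit{algebraic group} $G\subset GL(V)$ we mean a subgroup of finite index in the group of real points of a linear algebraic group. Such a group has finitely many components. Kernels and images of rational representations are again algebraic. In particular, an element of the image close to $1$ has a preimage close to $1$. A unipotent algebraic group is the exponential of its Lie algebra. By \cite{Mo}, the Lie algebra $\fg$ is the semidirect sum of its unipotent radical and a completely reducible subalgebra, which contains a conjugate of any completely reducible algebraic subalgebra.

A \textit{$G$--map} is a smooth map $f$ from an open subset of $V$ to $V$ with $Df\in G$ in each point. A \textit{$G$--field} is a vector field $\xi$ with $D\xi\in\fg$ in each point.

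Fix a composition series of the $\fg$--module $V$. Let $V_0\subset V_1$ be two consecutive terms, and put $W=V_1/V_0$ and $X=V/V_1$. We write $\fg_W$ for the image of $\fg$ in $\mathfrak{gl}(W)$, and consider the ideals
$$
\fg_1=\{a\in\fg:aV\subset V_1\},\qquad \fn=\{a\in\fg_1:aV_0=0\}.
$$
A polynomial $G$--field with $\xi(0)\in V_1$ induces a polynomial vector field on $W$. The fields obtained in this way form a graded Lie algebra $\fl(W)=W\oplus\fg_W\oplus\cdots$.

\subsection*{Definition}
The factor $W$ is \textit{full} if $\fl(W)$ consists of all polynomial vector fields. It is \textit{split} if $\fn$ induces all of $\mathfrak{gl}(W)$. It is \textit{critical} if it is full but not split.

\medskip

If $G$ is connected, a $G$--map on a convex set induces a map of $V/V_0\cong X\oplus W$ of the form
$$
(x,y)\mapsto(\psi(x),\ph(x,y))=(\psi(x),\ph_x(y)).
$$
We say that it has \textit{constant Jacobian along $W$} if $\det D\ph_x(y)$ does not depend on $y$. For general $G$ this is to be read locally, after composing with an element of $G$ which moves the derivative to the identity component.

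\subsection{The main result}\label{2.2}

\begin{thm*}
Let $G\subset GL(V)$ be an algebraic group. Let $f_k$ be $G$--maps on an open set which converge locally uniformly to a map $f$. If there are critical factors, assume that each $f_k$ has constant Jacobian along them. If $f$ is differentiable at $p$ with invertible derivative, then $Df(p)\in G$.
\end{thm*}

The proof will be completed in \ref{4.3}. Put $A=Df(p)$. Replacing $f_k$ by a diagonal sequence of the maps $v\mapsto t^{-1}(f_k(p+tv)-f_k(p))$, we may assume that the domains exhaust $V$ and that $f_k\to A$. Passing to a subsequence and multiplying by a fixed element, we may assume that $G$ is connected. The limit $A$ preserves each $G$--invariant subspace, and we have to show that $A\in G$.

From now on the index $k$ is mostly suppressed. All sequences of maps are defined on sets exhausting a vector space. Limits and the symbols $o(1)$ and $O(1)$ refer to $k\to\infty$, uniformly on compact sets. A degree count shows that a local diffeomorphism which is close to an invertible linear map on a ball is injective on a smaller ball. So on any given compact set $f$, $\psi$ and $\ph_x$ are invertible for large $k$. Given a splitting of $V$, we write $T_{WX}$ for the block of a linear map $T$ which maps $X$ to $W$, and so on. We abbreviate $T_{WW}$ to $T_W$.

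\subsection{Three kinds of factors}\label{2.3}
For fixed $x$ and $b\in V/V_0$, consider the vector field $Y_b=(\partial_b\ph)\circ\ph_x^{-1}$ on $W$. We call $W$ \textit{regular} for our sequence if $D\ph_x\to A_W$ and all $Y_b$ satisfy $\Delta^NY_b=0$, for a fixed $N$ and a fixed Euclidean metric.

We call $W$ \textit{classical} if $\dim W\geq2$ and the following hold for $\fs=\mathfrak{sl}(W)$ or $\fs=\mathfrak{sp}(W,\om)$: we have $\fg_W\subset\fs\oplus\R$, the image of $\fg_1$ contains $\fs$, and the Jacobian is constant along $W$. For $\dim W=2$ we regard $\fs$ as symplectic. We write $S$ for the corresponding group and $c(x)^{\dim W}$ for the Jacobian. Comparing volumes shows that $c$ converges to a positive constant. The divergence of $Y_b$ equals $\partial_b\log\det D\ph_x$, so it is constant on $W$. A classical factor is \textit{isolated} if already the image of $\fn$ contains $\fs$.

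\begin{prop*}
Each factor is regular, classical or split.
\end{prop*}
\begin{proof}
If $\fg_W$ commutes with a complex structure, then $\ph_x$ and $Y_b$ are holomorphic, so $W$ is regular.

Suppose that $\fl(W)$ is finite dimensional. For $b\in V$ the field $f_*b$ has derivative $(\partial_bDf)Df^{-1}\in\fg$, so its Taylor polynomials are $G$--fields. Hence the $Y_b$ are polynomials of bounded degree. For $w\in W$ the flow of $Y_w$ is conjugate under $\ph_x$ to translation by $tw$, so it converges to translation by $tA_Ww$. If the $Y_w$ were unbounded, a limit of $Y_w/\|Y_w\|$ would be a nonzero field with trivial flow. So they are bounded and $Y_w\to A_Ww$. Thus $W$ is regular.

Otherwise $\fg_W$ is absolutely irreducible and of infinite type. By Cartan's theorem (see \cite{GQS}), it is one of $\mathfrak{sl}(W)$, $\mathfrak{gl}(W)$, $\mathfrak{sp}(W)$ and $\mathfrak{csp}(W)$. Moreover, either $W$ is full or all fields in $\fl(W)$ have constant divergence. This needs an argument only for $\mathfrak{gl}(W)$ with $\dim W\geq 2$. There the quadratic fields are the sum of two irreducible modules, the divergence free fields and the multiples of the Euler field. Differentiating a cubic field shows that $\fl(W)$ contains the first. A field of non--constant divergence gives the second, and the quadratic fields generate all fields of higher degree.

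In each point, $v\mapsto D^2f(Df^{-1}v,Df^{-1}v)$ is a quadratic $G$--field. So if $W$ is not full, the Jacobian is constant along $W$. For critical $W$ this holds by assumption. Now let $W$ be non--split. If it is not classical, then $\fg_1$ induces only scalars on $W$. Since $D\ph_x(y)D\ph_x(0)^{-1}$ lies in the group generated by $\fg_1$ and has determinant one, $\ph_x$ is affine. Hence $W$ is regular.
\end{proof}

\section{Split and isolated factors}\label{3}
On these factors $D\ph_x$ need not be bounded. We remove them by composing with suitable $G$--maps.

\subsection{Families of symplectic maps}\label{3.1}
We use three results from symplectic topology.

\noindent
(S1) A linear map which is a uniform limit of symplectic embeddings of a ball is symplectic, see \cite[Section 2.2]{HZ}.

\noindent
(S2) For each ball in $(W,\om)$ there is $\delta>0$ such that the time one map of a compactly supported time dependent Hamiltonian of absolute value less than $\delta$ cannot displace the ball, see \cite{Ho}.

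\noindent
(S3) A closed exact Lagrangian submanifold of the cotangent bundle of a closed manifold meets the zero section, see \cite[2.3.B$''_4$]{Gr}.

\begin{lem*}
Let $X_0\subset X$ be vector spaces. Let $\theta:X\times W\to W$ be a sequence of smooth maps with $\theta(x,y)\to y$, such that each $\theta_x$ is symplectic. Suppose that $K:X\times W\to X_0^*$ converges to a linear function of $y$ and satisfies
\begin{equation}\label{ham}
\om(\partial_\xi\theta,\partial_w\theta)=\partial_wK(\xi)\qquad(\xi\in X_0,\ w\in W).
\end{equation}
Then one can add functions of $x$ to $K$ in such a way that $K\to0$ and
\begin{equation}\label{flat}
\partial_\xi K(\eta)-\partial_\eta K(\xi)+\om(\partial_\xi\theta,\partial_\eta\theta)=0\qquad(\xi,\eta\in X_0).
\end{equation}
\end{lem*}
\begin{proof}
Fix $\xi\in X_0$, and let $\tau_t$ be the translation flow of the linear Hamiltonian $\lim K(\xi)$. The isotopies $\tau_t^{-1}\theta_{t\xi}\theta_0^{-1}$ converge to $\tau_t^{-1}$, while their Hamiltonians tend to zero. Cutting these off outside a large ball, we see from (S2) that $\tau_t$ is trivial. So $K\to0$.

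Let $F$ be a translate of $X_0$, and view $K$ as a one--form on $F\times W$. By \eqref{ham}, the closed form $\Omega=\theta^*\om-\om+dK$ is annihilated by all vectors in $W$. So it is a closed form on $F$, and it is the left hand side of \eqref{flat}. We have to find a primitive of $\Omega$ which is $o(1)$. Work on a fixed ball in $X$. Let $\alpha$ be any primitive which depends smoothly on $F$. Choose a Lagrangian torus $L\subset W$, and identify a neighborhood of $L$ with a neighborhood of the zero section in $T^*L$. Let $\epsilon=o(1)$ be a positive bound for $|K|$ over $L$.

For a loop $\gamma:\R/\ell\Z\to F$ with $|\gamma'|\leq1$, the map
$$
(t,q)\mapsto\bigl(t,\ K(\gamma(t),q)(\gamma'(t)),\ \theta(\gamma(t),q)\bigr)
$$
is a Lagrangian embedding of the torus $\R/\ell\Z\times L$ into its cotangent bundle. It is homotopic to the zero section. By Stokes' theorem, the Liouville form has period $\int_\gamma\alpha$ on the first circle. Subtracting the constant one--form with the same periods makes the embedding exact, so (S3) gives $|\int_\gamma\alpha|\leq\epsilon\ell$.

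Hence the infimum $s(x)$ of $\int_\gamma\alpha+\epsilon\,\mathrm{length}(\gamma)$ over all paths in $F$ from a base point to $x$ is finite. It is a Lipschitz function with $|\alpha-ds|\leq\epsilon$ almost everywhere. Mollify $s$, use it for nearby translates of $X_0$ as well, and glue by a partition of unity on $X/X_0$. On a smaller ball this gives a smooth primitive $\alpha-ds$ of norm at most $2\epsilon$. We subtract it from $K$ and let the ball grow slowly with $k$.
\end{proof}

\subsection{Removing a factor}\label{3.2}

\begin{prop*}
Let $W$ be split or isolated. Then there is a sequence of $G$--maps converging to an element of $GAG$ for which $W$ is regular. It induces the same maps on $V/V_1$, and the other factors remain regular, classical or split, respectively.
\end{prop*}
\begin{proof}
In the split case put $\fs=\mathfrak{gl}(W)$, $S=GL^+(W)$ and $c=1$. Lift $\fs$ to a completely reducible subalgebra of $\fn$. Then $V=V'\oplus W$, where $\fs$ acts trivially on $V'\supset V_0$, and $X=V'/V_0$. The blocks $a_{WX}$ for $a\in\fg$ form a space $W\otimes\Xi$, where $\Xi\subset X^*$ is invariant. Hence $\ph_x$ depends only on $x$ modulo $\Xi^\perp$. Put $\theta_x=c(x)^{-1}\ph_x$, so that $D\theta_x\in S$. We construct $G$--maps
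$$
\Psi(v,y)=(v+\lambda(x,y),\theta_x(y)),\qquad x=v+V_0,\quad\lambda(x,y)\in V_0,
$$
which converge to an element of $G$. For $f\circ\Psi^{-1}$ we then have $\ph_x(y)=c(x)y$, so $W$ is regular. The maps on the other factors change only by translations and by a change of the parameter, which does not affect their kind.

If $\fs$ is not symplectic, then $\Hom(V',W)$ is an isotypic component of $\End(V)$. So $W\otimes\Xi\subset\fg$, and we can take $\lambda=0$.

Let $\fs=\mathfrak{sp}(W,\om)$. For $w\in W$, $\xi\in X^*$ and $p\in V_0$, let $[w;\xi,p]$ be the map $(v,y)\mapsto(\om(w,y)p,\xi(v)w)$. Then $\fg$ is the sum of $\fs$, its centralizer, and the span of the $[w;\xi,p]$ with $(\xi,p)$ in some subspace $\Gamma\subset X^*\oplus V_0$. The first projection of $\Gamma$ is $\Xi$. Let $P$ be the second one, and put $\Xi_0=\Gamma\cap X^*$, $Z=\Gamma\cap V_0$ and $X_0=\Xi_0^\perp$. By (S1), the limit of $\theta_0$ is symplectic. Multiplying $f$ from the left by fixed elements of $S$ and of $\exp(W\otimes\Gamma)$, we may assume that $\theta(x,y)\to y$.

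Putting $\langle p,\eta\rangle=\xi(\eta)$ for $(\xi,p)\in\Gamma$ and $\eta\in X_0$ gives a duality between $P/Z$ and $X_0/\Xi^\perp$. Consider the pairing $\om(w,w')+\langle p,\eta\rangle$ between $W\oplus P\subset V$ and $W\oplus X_0\subset V/V_0$. Checking on the three summands of $\fg$, we see that $G$ preserves it up to the conformal factor on $W$. In particular, the map $T$ induced by $Df$ on $P/Z$ depends only on $x$. So $Tp\equiv f(v+p)-f(v)$ modulo $Z$, and $T$ converges to an invertible map.

Choose a linear section $x\mapsto v(x)\in V'$, and let $F(x,y)$ be the $P$--component of $f(v(x),y)-f(v(x),0)$. Invariance of the pairing gives
$$
\om(\partial_\xi\ph,\partial_w\ph)=\partial_w\langle F,D\psi(\xi)\rangle\qquad(\xi\in X_0).
$$
Hence $\partial_\xi(\ph_x^*\om)=0$, so $\partial_\xi c=0$, and \eqref{ham} holds with $K=\langle T^{-1}F,\cdot\,\rangle$. As $K(x,0)=0$, this function depends only on $x$ modulo $\Xi^\perp$. Applying Lemma \ref{3.1} on $X/\Xi^\perp$, we may assume that $K\to0$ and that \eqref{flat} holds. Here $K$ has values in $\Xi/\Xi_0$.

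Choose a linear map $\iota:\Xi/\Xi_0\to P$ with $(\xi,\iota\xi)\in\Gamma$, and put $\lambda=\iota K$. Then $\Psi$ converges to the identity. Write $Y=D_x\theta=\sum w_i\otimes\xi_i$ and $a=\sum[w_i;\xi_i,\iota\xi_i]\in\fg$. By \eqref{ham},
$$
D\Psi=\exp(a)\,(1+\iota\Theta)\,D\theta_x,\qquad
\Theta(\eta)(\xi)=\partial_\eta K(\xi)-\tfrac12\om(Y\xi,Y\eta).
$$
By \eqref{flat}, the tensor $\Theta\in(\Xi/\Xi_0)\otimes\Xi$ is symmetric on $X_0$. So $\iota\Theta$ is a combination of elements $\iota\xi\otimes\xi'+\iota\xi'\otimes\xi$. For $\om(w,w')=1$, such an element is the commutator of $[w;\xi,\iota\xi]$ and $[w';\xi',\iota\xi']$. Hence $\iota\Theta\in\fg$, its square is zero, and $D\Psi\in G$.
\end{proof}

\section{Averaging}\label{4}

\subsection{Admissible errors}\label{4.1}
For an invariant subspace $V_0\subset V$, put
$$
\fe(V_0)=\{e\in\Hom(V,V_0): ea\in\fg\text{ for all }a\in\fg\text{ with }aV_0=0\}.
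$$
This is an associative algebra, and it grows with $V_0$. It contains each $e\in\fg$ with values in $V_0$, since then $ea=[e,a]$. It contains $g-1$ for each $g\in G$ acting trivially on $V/V_0$, since then $ga=gag^{-1}$.

\subsection*{Definition}
Let $B$ be a complement to $V_0$, and let $A\in GL(V)$ preserve $V_0$. A \textit{$V_0$--approximation} of $A$ is a sequence of smooth maps $\Phi:B\to V$ and continuous maps $M:B\to\End(V)$ such that

\noindent
(1) $M|_B=D\Phi$, $\Phi\to A|_B$ and $M|_{V_0}\to A|_{V_0}$;

\noindent
(2) in each point, $M=(1+e)g$ with $g\in G$, $e\in\fe(V_0)$ and $e=o(1)$.

\medskip

A sequence of $G$--maps converging to $A$ is a $0$--approximation. If $A$ has a $V$--approximation, then $A\in G$, since $G$ is closed. Modulo $V_0$, the map $\Phi$ is an exact solution for the image of $G$ in $GL(V/V_0)$. So the notions from \ref{2.3} apply to the factors of $V/V_0$. All pointwise choices below can be made Borel measurable.

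Let $W=V_1/V_0$ be the lowest factor of $V/V_0$. Let $G_1\subset G$ be the subgroup acting trivially on $X=V/V_1$. Let $N_W\subset GL(W)$ be the connected group generated by the image of $\fn$.

\begin{lem*}
For any $V_0$--approximation, $D\ph_x(y)D\ph_x(0)^{-1}$ lies in $N_W\cdot(1+o(1))$. If $W$ is classical and not isolated, then $D\ph_x\to A_W$.
\end{lem*}
\begin{proof}
The element $\gamma=g(x,y)g(x,0)^{-1}\in G_1$ is $1+o(1)$ on $V_0$. So it is the product of an element of $G_1$ which is trivial on $V_0$ and an element of $G_1$ of the form $1+o(1)$. Modulo $N_W$, the block $\gamma_W$ is therefore close to a fixed finite group. It is continuous in $y$ and trivial for $y=0$, which gives the first claim.

In the second case, $N_W$ consists of scalars and $\det\gamma_W=1$. Thus $D\ph_x(y)=(1+o(1))D\ph_x(0)$. Integrating along segments gives the result.
\end{proof}

\subsection{The inductive step}\label{4.2}

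\begin{prop*}
Suppose that $A$ has a $V_0$--approximation for which $W$ is regular, or classical and not isolated. Then there are a $G$--module $P$, an algebraic group $\hat G=(1+\fa)G$ on $V\oplus P$ with a $G$--invariant subspace $\fa\subset\Hom(X,V_0\oplus P)$, and a map $\hat A=A\oplus A_P$, such that

\noindent
(1) $\hat A$ has a $(V_1\oplus P)$--approximation for $\hat G$, which induces the maps $\psi$ on $X$;

\noindent
(2) if $\hat A\in\hat G$, then $A\in G$.
\end{prop*}
\begin{proof}
Write $B=X\oplus W$ with $W=B\cap V_1$. In the classical case, lift $\fs$ to a subalgebra of $\fg_1$, and take for $X$ its fixed space in $B\cong V/V_0$. Let $\av$ denote the mean over $y\in W$ with respect to a fixed smooth, even probability density of compact support. For a function $q$ put $q^\circ=q-\av q$. Then $\av\Phi$ and $\av M$ satisfy condition (1) for a $V_1$--approximation, and we have to analyze $\av M$.

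We fix $x$. Functions on $W$ will be viewed as functions of $y'=\ph_x(y)$, and derivatives on $W$ refer to $y'$. In both cases $D\ph_x\to A_W$. The density of $\av$ with respect to $y'$ is bounded in $C^1$. This follows from interior estimates for $\Delta^N$ in the regular case, and from constancy of the Jacobian in the classical case. So integration by parts shows, for a function $r$ and a vector field $Y$, that
\begin{equation}\label{parts}
\av\bigl(dr(Y)\bigr)=o(1)\quad\text{if $r=o(1)$, $Y=O(1)$ and $\operatorname{div}Y=O(1)$.}
\end{equation}

\smallskip\noindent
\textit{Step 1: A factorization.} Put
$$
\fu=\{a\in\fn:a_W=0\},\qquad\fz=\{a\in\fg_1:aV_1=0\}\subset\fu,\qquad U=\exp\fu.
$$
For $a\in\fu$, let $a^+:W\to V_0$ and $a^-:X\to W$ be the two blocks next to the diagonal. Then $aa'=a^+a'^-$ for $a,a'\in\fu$, and triple products vanish. For a map $T$ preserving $V_0$ and $V_1$, put $\sigma(T)=T_{V_0W}T_W^{-1}$. Choose $g_0\in Ug(x,0)$ such that $\sigma(g_0)$ is orthogonal to $\fu^+$. Choose a projection $\Pi:\Hom(X,W)\to\fu^-$. In the classical case $\fu^-=W\otimes\Xi_u$ for some $\Xi_u\subset X^*$, and we let $\Pi$ act on the factor $X^*$ only.

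The element $\gamma=g(x,y)g_0^{-1}\in G_1$ is $1+o(1)$ on $W$ and on $V_0$. The kernel of the action of $G_1$ on these two spaces is $U$. So $\gamma=uh$ with $u\in U$ and $h=1+o(1)\in G_1$. Changing $h$ by a small element of $U$, we achieve $\Pi h_{WX}=0$. Then
$$
h_W=\gamma_W,\qquad h_{WX}=(1-\Pi)\gamma_{WX},\qquad(\log u)^-=\Pi\gamma_{WX}.
$$
The columns of $\gamma_W$ and $\gamma_{WX}$ are among the fields $Y_b$ from \ref{2.3}. Hence the columns of $h_W-1$ and $h_{WX}$ are $o(1)$, and they are polyharmonic or have constant divergence. In either case their divergence is $o(1)$.

By definition of $\fe(V_0)$, the map $e(u-1)$ lies in $\fg$. It vanishes on $V_0$ and has values in $V_0$. So $u+e(u-1)=u(1+e(u-1))$ lies in $U$ and has the same $WX$--block as $u$. Renaming this element to $u=\exp a$, we obtain
\begin{equation}\label{fact}
M=(u+e)hg_0,\qquad a^-=\Pi\gamma_{WX}.
\end{equation}
There is no bound on $a$ or on $g_0$.

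\smallskip\noindent
\textit{Step 2: The block $a^+$.} The map $\sigma(M)$ is the derivative with respect to $y'$ of the $V_0$--component of $\Phi$. So $\sigma(M)=\sigma(A)+DR$ for a $V_0$--valued function $R=o(1)$. On the other hand, \eqref{fact} gives
$$
\sigma(M)=a^++\sigma(g_0)+o(1)(1+|\sigma(g_0)|).
$$
Take the mean, and use \eqref{parts} and $\sigma(g_0)\perp\fu^+$. This shows that $\sigma(g_0)$ and $\av a^+$ are $O(1)$. Consequently
\begin{equation}\label{grad}
(a^+)^\circ=DR+o(1).
\end{equation}

\smallskip\noindent
\textit{Step 3: The mean of $M$.} Since $h-1$ has values in $V_1$, the product $(u-1)(h-1)$ is obtained by applying $a^+$ to the columns of $h_W-1$ and $h_{WX}$. Its mean is $o(1)$ by \eqref{grad} and \eqref{parts}. Hence
$$
(\av M)g_0^{-1}=\av u+o(1)=\exp(\av a)+Q+o(1),\qquad Q=\tfrac12\av\bigl((a^\circ)^2\bigr).
$$
The error lies in the algebra $\fe'\subset\fe(V_1)$ generated by $\fe(V_0)$ and the elements $g-1$ for $g\in G_1$. In the classical case we only admit $g$ with $g_W\in S$ here.

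As $\av a^+$ is bounded, $\av a$ is the sum of a bounded element of $\fu$ and an element of $\fz$. Since $\fu\fz\subset\fz$ and $\fz\fu=0$, we get $\exp(\av a)=u_1+z$, with $u_1\in U$ bounded and $z\in\fz$. Both $z$ and $Q$ vanish on $V_1$. With $g_1=u_1g_0\in G$ we therefore have
\begin{equation}\label{mean}
\av M=(1+z+Q+e')g_1,\qquad e'\in\fe',\quad e'=o(1).
\end{equation}
In particular $g_1|_{V_1}\to A|_{V_1}$.

For small $e''\in\fe(V_1)$ and arbitrary $z''\in\fz$, the identity
\begin{equation}\label{absorb}
1+z''+e''=(1+e'')\bigl(1+(1+e'')^{-1}z''\bigr)
\end{equation}
has its last factor in $1+\fz\subset G$. Note that $Q\in\fe(V_1)$. So if $Q\in\fz+o(1)$, the proposition holds with $P=0$ and $\fa=0$.

\smallskip\noindent
\textit{Step 4: The quadratic term.} Let $E$ be the quotient of $\Hom(X,V_0)$ by its intersection with $\fg$. For $a,a'\in\fu$ let $\beta(a,a')\in E$ be the class of $aa'$. This is symmetric, because commutators lie in $\fg$. So it depends on $a$ only through $a^+$, and also only through $a^-$. For $\Lambda\in E^*$ and fixed $a'$, formula \eqref{grad} gives
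\begin{equation}\label{beta}
\Lambda\beta(a^\circ,a')=\Lambda(DR\circ a'^-)+o(1).
\end{equation}

In the regular case, the left hand side is polyharmonic, being a linear function of $(a^-)^\circ$. It tends to zero in $H^{-1}_{loc}$, and hence it is $o(1)$. So $a^\circ$ is $o(1)$ modulo the radical of $\beta$. Thus $Q\in\fz+o(1)$, which finishes this case.

In the classical case, the forms $\Lambda\beta$ are an $S$--module of bilinear forms on $W\otimes\Xi_u$. Now $W^*\otimes W^*$ is a sum of pairwise non--isomorphic, absolutely irreducible modules $T$. So our module has the form $\bigoplus T\otimes\mathcal M_T$, where $\mathcal M_T$ consists of symmetric or of skew forms on $\Xi_u$. For $m\in\mathcal M_T$ and $\xi\in\Xi_u$, consider the vector field $Y=m((a^-)^\circ,\xi)$ on $W$. Formula \eqref{beta} with $a'^-=w\otimes\xi$ shows that for each $\tau\in T$ there is a function $r$ with
\begin{equation}\label{exact}
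\tau(Y,\cdot\,)=dr+o(1),\qquad r=o(1).
\end{equation}

Let $T$ be non--trivial, so that it is $S^2W^*$, or $\Lambda^2W^*$ with $\dim W\geq3$, or $\Lambda_0^2W^*$ with $\dim W\geq4$. For $w\neq0$, the forms $\tau(w,\cdot\,)$ with $\tau\in T$ then span a space of dimension at least two. Hence the operator $\mathcal P:Y\mapsto(d\,\tau(Y,\cdot\,))_{\tau}$ has injective symbol. By \eqref{exact}, both $Y$ and $\mathcal PY$ tend to zero in $H^{-1}_{loc}$. For a cutoff function $\chi$, the Fourier transform gives
$$
\|\chi Y\|_{L^2}\leq C\bigl(\|\mathcal P(\chi Y)\|_{H^{-1}}+\|\chi Y\|_{H^{-1}}\bigr)=o(1).
$$
Since $(\tau\otimes m)(a^\circ,a^\circ)$ is a quadratic expression in such fields $Y$, its mean is $o(1)$. This finishes the proof unless $\fs$ is symplectic.

In the symplectic case, the summand $T=\R\om$ remains. Let $\Xi_0\subset\Xi_u$ be the common radical of the forms in $\mathcal M_{\R\om}$. It is $G$--invariant, and $\fz^-\subset W\otimes\Xi_0$. Put $X_0=\Xi_0^\perp$ and
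$$
\Omega(\xi,\eta)=\av\om\bigl((a^-)^\circ\xi,(a^-)^\circ\eta\bigr)\qquad(\xi,\eta\in X_0).
$$
The class of $Q$ in $E$ is then $\beta_0(\Omega)+o(1)$, for a linear map $\beta_0$ from $\Lambda^2(\Xi_u/\Xi_0)$ to the span of the values of $\beta$. This map is $G$--equivariant if the action on its source is multiplied by the factor by which $G$ rescales $\om$. Each $\xi\in X_0$, viewed as a functional on $\Xi_u$, is a sum of functionals $m(\cdot,\xi')$ with $m\in\mathcal M_{\R\om}$. So \eqref{exact} gives
\begin{equation}\label{hamil}
\om\bigl((a^-)^\circ\xi,\cdot\,\bigr)=dr+o(1),\quad r=o(1)\qquad(\xi\in X_0).
\end{equation}
The form $\Omega$ need not be small. We show that up to $o(1)$ it has a small primitive, which we then adjoin as a new variable.

\smallskip\noindent
\textit{Step 5: A primitive.} The blocks $b_{WX}$ for $b\in\fg$ form a space $W\otimes\Xi$. The $W$--isotypic component $b'$ of $b$ under $\fs$ lies in $\fg_1$. It satisfies $b'_W=0$ and $b'_{WX}=b_{WX}$. This shows that $\Xi$ is invariant, so $\ph_x$ depends only on $x$ modulo $\Xi^\perp$.

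If $bV_1=0$, then $b'\in\fz$, so $b_{WX}\in W\otimes\Xi_0$. Apply this to $gb'g^{-1}-b'$, with arbitrary $b$ and with $g\in G$ trivial on $V_1$. It follows that such $g$ act trivially on
$$
P=\Xi/\Xi_0=(X_0/\Xi^\perp)^*.
$$
We let $G$ act on $P$ by the natural action, multiplied by the factor by which it rescales $\om$. This action factors through $G|_{V_1}$, so the action of $g_1$ converges to a map $A_P$. We also see that the elements of $\fg$ vanishing on $V_1$ act trivially on $(W\oplus X_0)/\Xi^\perp$. Since $g_0^{\pm1}$ is bounded on $V_1$, it is bounded on this space too.

For $\xi\in X_0$, let $\tilde\partial_\xi$ be the derivative at fixed $y$ in the direction $D\psi^{-1}\xi$. By the last remark, $\gamma_{WX}\xi=\tilde\partial_\xi\ph+D\ph_x(w)$ for a bounded vector $w$ independent of $y$. Hence
$$
\tilde\partial_\xi(\ph^\circ)=(a^-)^\circ\xi+Y'_\xi,
$$
where $Y'_\xi$ is $o(1)$ and has constant divergence. Define a one--form on $X$ by
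$$
\kappa=\tfrac12\av\om(\ph^\circ-A_Wy,\ d_x\ph^\circ),\quad\text{so that}\quad
d\kappa(\xi,\eta)=\av\om(\partial_\xi\ph^\circ,\partial_\eta\ph^\circ).
$$
The field $\ph^\circ-A_Wy$ is $o(1)$ together with its first derivatives. So \eqref{hamil} and \eqref{parts} show that on $X_0$ we have $\psi_*\kappa=o(1)$ and $d\psi_*\kappa=\Omega+o(1)$. Both $\kappa$ and $\psi_*\kappa$ come from $X/\Xi^\perp$.

Let $\mu(x)\in P$ be the restriction to $X_0$ of $\psi_*\kappa$ at the point $\psi(x)$. For $C\in\Hom(X/\Xi^\perp,P)$ put $(\alt C)(\xi,\eta)=C(\xi)(\eta)-C(\eta)(\xi)$, where $\xi,\eta\in X_0$. We have shown that
$$
\mu=o(1),\qquad\alt C=\Omega+o(1)\quad\text{for }C=D\mu\circ D\psi^{-1}.
$$

\smallskip\noindent
\textit{Step 6: The new group.} Let $\fa$ consist of all sums $Q_1+C_1$ with $Q_1\in\Hom(X,V_0)$ and $C_1\in\Hom(X/\Xi^\perp,P)$, such that $\alt C_1\in\Lambda^2(\Xi_u/\Xi_0)$ and the class of $Q_1$ is $\beta_0(\alt C_1)$. This space is $G$--invariant and $\fa^2=0$. So $\hat G=(1+\fa)G$ is an algebraic group. Suppose that $\hat A=(1+Q_1+C_1)g$. Then $C_1=0$, so $Q_1\in\fg$ and $A\in G$. This proves (2).

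Put $\hat\Phi=(\av\Phi,\mu)$ and
$$
\hat M=(1+z+Q+C+e')g_1\in\End(V\oplus P).
$$
By \eqref{mean}, these satisfy condition (1) in the definition of an approximation. By Steps 4 and 5, we have $Q+C\in\fa+e_1+e_2$ with
$$
e_1\in\fe(V_1)\cap\Hom(X,V_0),\qquad e_2\in\Hom(X/\Xi^\perp,P),\qquad e_1,e_2=o(1).
$$
In view of \eqref{absorb} for $\hat G$, it remains to check that $e'$, $e_1$ and $e_2$ lie in the algebra $\fe(V_1\oplus P)$ formed with $\hat\fg$.

The elements of $\hat\fg$ vanishing on $V_1\oplus P$ are sums of an element $b\in\fg$ with $bV_1=0$ and an element of $\fa$. The products $e'b$ and $e_1b$ lie in $\fg$ and vanish on $V_1$, so they act trivially on $P$, as required. Since $b$ maps $X_0$ to $\Xi^\perp$ modulo $V_1$, the product $e_2b$ vanishes on $X_0$ and so lies in $\fa$. Next, $e_1\fa=e_2\fa=0$.

Finally, let $Q_1+C_1\in\fa$. We need $e'Q_1\in\fg$, and it suffices to check this on the generators of $\fe'$. For $e\in\fe(V_0)$ and $a,a'\in\fu$ we have $(ea)a'\in\fg$, and modulo $\fg$ the map $Q_1$ is a sum of products $aa'$. An element $g\in G_1$ with $g_W\in S$ acts trivially on the image of $\beta_0$, so $(g-1)Q_1\in\fg$.
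\end{proof}

\subsection{Proof of Theorem \ref{2.2}}\label{4.3}
By Propositions \ref{2.3} and \ref{3.2}, we may assume that each factor is regular, or classical and not isolated. Starting from the $0$--approximation $f_k$, we apply Proposition \ref{4.2} to the factors in increasing order.

Passing from $G$ to $\hat G$ changes neither the maps nor the group induced on $X$. So the remaining factors stay regular or classical. None of them becomes isolated or split. Indeed, $\hat\fg=\fg+\fa$ with $\fa$ in the unipotent radical. So a completely reducible lift of $\fs$ or $\mathfrak{gl}(W)$ to the ideal $\hat\fn$ is conjugate into $\fg$, and hence into $\fn$.

After the last factor we have an approximation with respect to the whole space, so the limit lies in the last group. By part (2) of the proposition, $A\in G$. \qed

\section{Examples}\label{5}

\subsection{Groups without critical factors}\label{5.1}
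A \textit{flat $G$--structure} on a manifold is given by an atlas whose chart changes are $G$--maps.

\begin{kor*}
Let $G$ be an algebraic group without critical factors. Then the automorphism group of any flat $G$--structure is closed in the diffeomorphism group for the compact--open topology. This applies in each of the following cases.

\noindent
(1) $\fg$ does not induce the full algebra $\mathfrak{gl}(W)$ on any composition factor. In particular, $G$ may be any connected perfect Lie subgroup of $GL(V)$, or any unipotent algebraic group.

\noindent
(2) $G$ is of finite type.

\noindent
(3) $G$ is reductive.
\end{kor*}
\begin{proof}
The first statement is Theorem \ref{2.2}, applied in charts. In cases (1) and (2) there are no full factors. Connected perfect linear groups are algebraic by a theorem of Chevalley, and they act with determinant one on each factor.

In case (3), let $W$ be full. Choose an invariant splitting $V=V'\oplus W$ with $V_0\subset V'$ and $W\subset V_1$. A quadratic $G$--field is given by a symmetric bilinear map $T$ with $T(v,\cdot\,)\in\fg$ for all $v$. Then $T(W,V')\subset W\cap V'=0$, so $T(w,\cdot\,)\in\fn$ for $w\in W$. Since $W$ is full, these maps span $\mathfrak{gl}(W)$. So $W$ is split.
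\end{proof}

Already unipotent groups lead to nonlinear equations. Let $G$ consist of the maps
$$
(x,y,z)\mapsto(x,\ y+\langle p,x\rangle,\ z+yp+Cx),\qquad\operatorname{tr}C=\tfrac12|p|^2,
$$
of $\R^n\oplus\R\oplus\R^n$. The $G$--maps are $(x,\,y+u(x),\,z+y\nabla u+w(x))$, where $u$ is harmonic and $\operatorname{div}w=\frac12|\nabla u|^2$.

A simple example of a classical factor which is not isolated comes from the perfect group $SL(W)\ltimes\mathfrak{sl}(W)$ acting on $W\oplus W$. Here the $G$--maps are $(\ph(y),\,D\ph(y)v+w(\ph(y)))$, with $\ph$ volume preserving and $w$ divergence free.

\subsection{Tori}\label{5.2}
The torus $T^n=\R^n/\Z^n$ carries a standard flat $G$--structure for each $G\subset GL(n,\R)$. Here critical factors cause no difficulty.

\begin{thm*}
Let $G\subset GL(n,\R)$ be any algebraic group.

\noindent
(1) The group of diffeomorphisms of $T^n$ with derivative in $G$ is $C^0$--closed in the diffeomorphism group.

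\noindent
(2) Each of its elements acts on $H_1(T^n,\R)=\R^n$ by an element of $G$.
\end{thm*}
\begin{proof}
Let $f$ be the lift of an automorphism, and let $A$ be its action on homology. Then $f_k(v)=f(kv)/k$ converges to $A$. By Theorem \ref{2.2}, both parts follow once we know that each such $f$ has constant Jacobian along all critical factors. Composing with a linear map, we may assume that $G$ is connected.

Let $W=V_1/V_0$ be critical, and suppose that the claim holds for the critical factors of $V_0$. Treat the factors of $V_0$ as in \ref{4.3}. This gives an approximation which induces the same maps on $V/V_0$ as the $f_k$, and for which $W$ is not split. Lemma \ref{4.1} applies to it. Since $Df_k(v)=Df(kv)$, the map $f$ itself satisfies $D\ph_x(y)D\ph_x(0)^{-1}\in N_W$ for all $x$ and $y$.

Now $N_W$ is a proper connected normal subgroup of $GL^+(W)$. If $N_W\subset SL(W)$, we are done. Otherwise $N_W$ consists of scalars and $\dim W\geq2$. Then the symmetry of second derivatives forces $D\ph_x$ to be constant.
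\end{proof}

\subsection*{Remark \thesubsection}
On a critical factor, arbitrary diffeomorphisms of $W$ occur, and their derivatives act on other factors. The standard example is the lift of diffeomorphisms to the tangent bundle. Without the assumption on Jacobians, the density in \eqref{parts} need not be bounded in $C^1$, and our proof breaks down. Particular groups of this kind can still be treated, since rigidity passes to intersections and holds for groups defined by linear equations. We know of no algebraic group for which it fails.

\end{document}
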